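\documentclass{article}
\usepackage[left=1.25in,right=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem*{remark}{Remark}
\newtheorem*{question}{Question}
\newcommand{\Fib}{\operatorname{Fib}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\one}{\mathbf 1}
\newcommand{\pa}[3]{\langle #1|#2|#3\rangle}

\title{Fusion categories that do not lift to characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct fusion categories in characteristic $p=2$ and $p=3$ which cannot be lifted to characteristic zero, or even modulo $p^2$. Their Grothendieck rings have no categorification in any other characteristic. This settles the lifting problem for fusion categories in the negative. The examples are generated by Fibonacci objects and categorify Hecke rings of types $B_n$, $F_4$ and $G_2$. For every Weyl group, we determine all characteristics in which such a category exists.
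\end{abstract}

\section{Introduction}

Etingof, Nikshych and Ostrik proved that a fusion category over an algebraically closed field of characteristic $p$ lifts to characteristic zero whenever its global dimension is nonzero \cite[Theorem 9.3]{ENO}; see also \cite{Eti} and \cite[Section 9.16]{EGNO}. Their proof does not apply in global dimension zero. The familiar categories of dimension zero, such as pointed categories and the Verlinde category $\mathrm{Ver}_p$, nevertheless lift as fusion categories, once ramification is allowed. The \emph{lifting problem} asks whether every fusion category does.

The following sharper question goes back to Liu, Palcoux and Ren. It was recorded as open in October 2026 by Dong, Palcoux and Plessis \cite{DPP}.

\begin{question}
Is there a fusion ring which has a categorification in positive characteristic, but none in characteristic zero?
\end{question}

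We look for examples among composites of Fibonacci categories. Liu classified the composed inclusions of two $A_4$ subfactors \cite{Liu}. In categorical terms, two distinct objects of a unitary tensor category with $x^2=1+x$ and $y^2=1+y$ are either free or satisfy a braid relation $xyx\cdots=yxy\cdots$ of length $2$ or $3$. The lengths $4,\dots,10$ were excluded independently by Izumi, Morrison and Penneys \cite{IMP}. Recently He and Liu treated any finite number of such objects over $\mathbb C$, without assuming unitarity \cite{HL1,HL2}. The fusion rules form the Hecke ring $H(W)$ of a Coxeter group $W$, and the finite irreducible groups that occur are those of type $ADE$.

We show that the remaining Weyl groups occur as well, each in exactly one characteristic.

\begin{theorem}\label{main1}
For $p=2$ and $p=3$, there is a fusion category over $\overline{\mathbb F}_p$ whose Grothendieck ring has no categorification over any commutative local ring in which $p\neq0$. Its rank can be taken to be $8$ for $p=2$ and $12$ for $p=3$.
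\end{theorem}

Thus the Question has a positive answer, and the lifting problem has a negative one. The example of rank $8$ has the fusion rules
$$x^2=1+x,\qquad y^2=1+y,\qquad xyxy=yxyx.$$
It is the first member of an infinite family.

\begin{theorem}\label{main2}
Let $W$ be a finite irreducible Coxeter group, not of type $I_2(m)$ with $m\geq7$. Let $k$ be an algebraically closed field of characteristic $p\geq0$. Then $H(W)$ has a categorification over $k$ if and only if one of the following holds:

(1) $W$ is of type $A$, $D$ or $E$;

(2) $p=2$, and $W$ is of type $B_n$, $n\geq2$, or $F_4$;

(3) $p=3$, and $W$ is of type $G_2$.
\end{theorem}

The proof starts from the method of \cite{Liu}. The generator, here the isomorphism between the two sides of a braid relation, is written as a matrix indexed by paths on a graph. It is determined recursively by its value at one vertex, and the recursion hardly depends on the length $m$ of the relation. So all $m$ can be handled together, by comparing the solutions that arrive at the far end of the graph from its two sides.

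We carry this out over an arbitrary local ring. For $m=3$ the generator has integral coefficients, so the $ADE$ categories exist in every characteristic. For $m\geq4$ the comparison says that a product of $m+2$ explicit $3\times3$ matrices is the identity. If the two Fibonacci subcategories have the same associator, this is the period $5$ found by Liu. If their associators are Galois conjugate, it becomes $2=0$ for $m=4$ and $3=0$ for $m=6$.

To realize these two exceptions, we fold an $ADE$ category in characteristic $p$ along a diagram automorphism of order $p$. The free orbits of simple objects can then be discarded, and the fixed ones form a new fusion category.

Two ingredients are taken from elsewhere. The path model of Section 3.1, and the passage from rank two to higher rank in Section 5.1, are due to He and Liu over $\mathbb C$ \cite{HL1}, who build on an approach of Valvekens. We include proofs because we need them over other rings. The folding is a form of the Brauer construction. It is close to Lusztig's folding of Hecke categories \cite{Lus,Eli}, to Treumann's Smith theory \cite{Tre}, and to Ostrik's Frobenius functor \cite{Ost}.

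We do not know whether there are non-liftable fusion categories for $p\geq5$. For $I_2(m)$ with $m\geq7$, we obtain only the necessary condition in Theorem \ref{obstruction}.

\section{Background}

We refer to \cite{EGNO} for monoidal and module categories. Throughout, $\Lambda$ is a nonzero commutative local ring, for example a field.

\subsection{Categorifications and liftings}

\begin{definition}
A \emph{categorification} over $\Lambda$ of a fusion ring with basis $\{x_i\}$ is an additive, $\Lambda$-linear, rigid monoidal category with objects $X_i$, one of them the unit, such that

(1) $\Hom(X_i,X_j)=0$ for $i\neq j$, and $\Hom(X_i,X_i)=\Lambda$;

(2) every object is a finite direct sum of the $X_i$;

(3) $X_i\otimes X_j$ decomposes in the same way as $x_ix_j$.
\end{definition}

Over an algebraically closed field $k$, this is a fusion category with the given Grothendieck ring. A \emph{lifting} of a fusion category $\mathcal C$ over $k$ is a categorification over a local ring with residue field $k$ whose reduction is $\mathcal C$.

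\subsection{Hecke rings}

Let $(W,S)$ be a finite Coxeter system with identity $e$ and length function $\ell$. We write $sw>w$ when $\ell(sw)>\ell(w)$, and similarly on the right. The fusion ring $H(W)$ has basis $\{h_w\}_{w\in W}$, duality $h_w\mapsto h_{w^{-1}}$, and multiplication
$$h_sh_w=\begin{cases}h_{sw},&sw>w;\\ h_{sw}+h_w,&sw<w.\end{cases}$$
For $J\subset S$, a categorification of $H(W)$ contains one of $H(W_J)$, where $W_J=\langle J\rangle$.

\subsection{Fibonacci categories}

Let $a\in\Lambda$ satisfy $a^2+a=1$. Then $a$ is a unit, and the matrix
$$\Phi(a)=\begin{bmatrix}a&a\\1&-a\end{bmatrix}$$
satisfies $\Phi(a)^2=1$. All our matrices act on columns.

The category $\Fib(a)$ has objects $\one,\tau$ with $\tau\otimes\tau=\one\oplus\tau$. Its associator is $\Phi(a)$ on $\Hom(\tau,\tau^{\otimes3})$, with the intermediate channels ordered as $\one,\tau$, and is $1$ on all other blocks. The pentagon equations are identities in $\mathbb Z[a]/(a^2+a-1)\subset\mathbb R$, where they hold for the usual Fibonacci category. Since the upper left entry of $\Phi(a)$ is a unit, $\tau$ is self-dual.

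The following fact is well known over $\mathbb C$. It is proved over $\Lambda$ in the Appendix.

\begin{lemma}\label{fib}
Every categorification of $H(A_1)$ over $\Lambda$ is equivalent to some $\Fib(a)$. If a linear monoidal functor $\Fib(a)\to\Fib(b)$ sends $\tau$ to $\tau$, then $a=b$ and the functor is monoidally isomorphic to the identity.
\end{lemma}

\section{The embedding into a path model}

\subsection{Paths and the connection}

For each $s\in S$, fix a root $a_s\in\Lambda$ of $a^2+a=1$, such that conjugate generators have the same root. Let $\mathcal M$ be the category of $W$-graded free $\Lambda$-modules of finite rank. Let $[w]$ be the module $\Lambda$ in degree $w$.

For a coset $\{w,sw\}$ with $sw>w$, identify $[w],[sw]$ with $\one,\tau$. This makes $\mathcal M$ a direct sum of regular left $\Fib(a_s)$-modules. Write $L_s$ for the action of $\tau$. In the same way, the cosets $\{w,wr\}$, for $r\in S$, give a right action of $\Fib(a_r)$, and we write $R_r$ for the action of $\tau$.

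A double coset $\langle s\rangle y\langle r\rangle$ has four or two elements. In the first case, the corresponding summand of $\mathcal M$ is $\Fib(a_s)\boxtimes\Fib(a_r)$. In the second case $sy=yr$, so $a_s=a_r$, and we give the summand the structure of the regular bimodule. Thus $\mathcal M$ is a bimodule category for every pair $(s,r)$. In particular, we have isomorphisms
$$L_sR_r\longrightarrow R_rL_s,$$
which we call the \emph{connection}.

\begin{notation}
A left \emph{step} of colour $s$ from $w$ is either the move to $sw$, written as the bit $0$, or, when $sw<w$, a stay at $w$, written as the bit $1$. Both are said to use the edge $\{w,sw\}$. These steps form a basis of $L_s[w]$, graded by their endpoints. Right steps are defined likewise. The edge $\{y,sy\}$ is \emph{$r$-critical} if $sy=yr$.
\end{notation}

A basis vector $(\rho,u)$ of $L_sR_r[y]$ is a right step $\rho$ followed by a left step $u$. A basis vector $(u',\rho')$ of $R_rL_s[y]$ is a left step followed by a right step. By its definition, the connection is given by two rules.

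\begin{itemize}
\item[(a)] If $\{y,sy\}$ is not $r$-critical, then $u'=u$ and $\rho'=\rho$. The two right steps change the length by the same amount.
\item[(b)] If $\{y,sy\}$ is $r$-critical, then $u'=\rho$ and $\rho'=u$, with one exception: for $sy<y$, the pair $(0,0),(1,1)$ is sent to the pair $(0,0),(1,1)$ by the matrix $\Phi(a_r)$.
\end{itemize}

Let $G$ be a product of functors $L_s$, so that $G[w]$ has a basis of paths from $w$. For $wr>w$, iterating the connection gives an isomorphism
$$c_G:G[wr]\longrightarrow R_rG[w],$$
the \emph{transport}. It reads a path from $wr$ one bit at a time, and writes a \emph{lower path} from $w$. The current right step, which is initially $0$, is called the \emph{carry}. We write the output as $(\text{lower path};\text{final carry})$.

\subsection{Module functors}

\begin{definition}
An object of $\mathcal E$ is a linear endofunctor of $\mathcal M$, equipped with a right $\Fib(a_r)$-module functor structure for every $r\in S$. A morphism is a natural transformation which respects all of these structures.
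\end{definition}

The category $\mathcal E$ is monoidal under composition. The bimodule structures give monoidal functors $\Fib(a_s)\to\mathcal E$ with $\tau\mapsto L_s$. So $L_s$ is self-dual, and $L_sL_s\cong\mathrm{Id}\oplus L_s$ in $\mathcal E$.

\begin{lemma}\label{initial}
Let $G,G'$ be products of functors $L_s$, and let $\eta_e:G[e]\to G'[e]$. Along each reduced word, define
\begin{equation}\label{recursion}
\eta_{wr}=c_{G'}^{-1}\,R_r(\eta_w)\,c_G,\qquad wr>w.
\end{equation}
Then $\eta_e$ extends to a morphism $G\to G'$ in $\mathcal E$ if and only if each $\eta_w$ is independent of the reduced word. The extension is unique, and it is invertible if $\eta_e$ is.
\end{lemma}

\begin{proof}
For a fixed $r$, the category $\mathcal M$ is the sum of the regular right modules generated by the objects $[w]$ with $wr>w$. A transformation of module functors out of a regular module can be prescribed freely on the generator. Its value on the other object $[wr]$ is then given by (\ref{recursion}).
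\end{proof}

\subsection{The embedding in rank two}

From here to the end of Section 4, $W=\langle s,t\rangle$ is dihedral of order $2m$, with $m\geq3$ and longest element $\Delta$. The edges of the left steps form a cycle of length $2m$, made of two arcs from $e$ to $\Delta$. For $r\in\{s,t\}$, the \emph{$r$-arc} passes through the elements whose reduced word ends in $r$.

Only $\Delta$ has more than one reduced word. Hence there are exactly two $r$-critical edges: the \emph{bottom} edge $\{e,r\}$ on the $r$-arc, and the \emph{top} edge $\{\Delta r,\Delta\}$ on the other arc.

\begin{definition}
Given units $\mu_s,\mu_t\in\Lambda$, the \emph{twisted connection} is obtained by multiplying the coefficients of rule (b), at the top edge only, by $\mu_r^{h-h'}$. Here $h,h'\in\{1,0,-1\}$ are the changes of length along the right steps $\rho,\rho'$.
\end{definition}

\begin{proposition}\label{embedding}
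Let $\mathcal C$ be a categorification of $H(I_2(m))$ over $\Lambda$. There are roots $a_s,a_t$, equal if $m$ is odd, and a linear equivalence $\mathcal C\cong\mathcal M$ under which $X_r\otimes-$ becomes $L_r$, $-\otimes X_r$ becomes $R_r$, and the associator becomes a twisted connection.
\end{proposition}

\begin{proof}
We may assume that $\mathcal C$ is strict. By Lemma \ref{fib}, we identify the subcategory generated by $X_r$ with some $\Fib(a_r)$. For $w\neq\Delta$, take $X_w$ to be the product of $X_s$ and $X_t$ along the reduced word of $w$. For each reduced word of $\Delta$, fix an isomorphism from the corresponding product to $X_\Delta$.

For generators $q,r$, this specifies isomorphisms $X_qX_w\to X_{qw}$ and $X_wX_r\to X_{wr}$ whenever the length increases. They identify all cosets with regular modules, and hence $\mathcal C$ with $\mathcal M$.

Suppose $y$ is the shortest element of a double coset $\langle q\rangle y\langle r\rangle$ with four elements. The two resulting isomorphisms $X_qX_yX_r\to X_{qyr}$ belong to the same reduced word, so they agree. Therefore rule (a) holds. Rule (b) holds at the bottom edge by the definition of $\Fib(a_r)$.

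At the top edge, put $y=\Delta r$ and $q=\Delta r\Delta$. The objects $X_y,X_\Delta$ span the regular left $\Fib(a_q)$-module. The right action on it is therefore given by a monoidal functor $\Fib(a_r)\to\Fib(a_q)$ sending $\tau$ to $\tau$. By Lemma \ref{fib} we have $a_r=a_q$, which gives $a_s=a_t$ for odd $m$. By the same lemma, rule (b) holds after the isomorphism $X_yX_r\to X_\Delta$ is multiplied by a suitable unit $\nu$. This multiplies the basis vector of a right step by $\nu^{-h}$. So in the original bases we have a twisted connection.
\end{proof}

\section{Dihedral groups}

\subsection{The potential generator}

Put $r_j=s$ for odd $j$ and $r_j=t$ for even $j$, and let $w_j=r_1\cdots r_j$ for $0\leq j\leq m$. Let $G$ and $G'$ be the alternating products of $m$ functors in which $L_s$, respectively $L_t$, acts first. We call their basis vectors \emph{$s$-paths} and \emph{$t$-paths}. Each is a string of $m$ bits.

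\begin{definition}
Let $U_0:G[e]\to G'[e]$ send $0^m$ to $0^m$. The \emph{potential generator} $U_j:G[w_j]\to G'[w_j]$ is obtained from $U_0$ by the recursion (\ref{recursion}). Define $\widetilde U_j$ in the same way, with the roles of $s$ and $t$ exchanged.
\end{definition}

The map $\widetilde U_m$ is the inverse of the map obtained from $U_0$ along the other reduced word of $\Delta$. So the recursion is independent of the reduced word if and only if
\begin{equation}\label{flat}
\widetilde U_mU_m=1.
\end{equation}
We compute first with the untwisted connection.

\begin{notation}
Fix $1\leq j\leq m$ and put $d=m-j$. Let each of $\alpha,\gamma$ be empty, $1$ or $010$, and let $\beta$ be a concatenation of copies of $1$ and $010$. If their total length $c$ is at most $j$, we write
$$\pa\alpha\beta\gamma=\alpha\,0^d\,\beta\,0^{j-c}\,\gamma.$$
This denotes an $s$-path from $w_j$ if $\alpha$ is nonempty, and a $t$-path otherwise. It makes the loop $\alpha$, climbs to $\Delta$, makes the loop $\beta$, descends, and makes the loop $\gamma$. We also use the $s$-paths
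$$o^u=0^{j-1}\,u\,0^d,\qquad u=0,1.$$

Write $\Phi_j=\Phi(a_{r_j})$. Let $\Phi_j^{13}$ and $\Phi_j^{23}$ be the $3\times3$ matrices which act by $\Phi_j$ on the two indicated coordinates and fix the other one. Let $\pi$ exchange the first two coordinates, and put
$$Q_j=\pi\Phi_j^{23}=\Phi_j^{13}\pi.$$
\end{notation}

The next lemma shows that the transport does not depend on $m$.

\begin{lemma}\label{transport}
Let $\beta$ be one of the strings below. If its length is even, assume $c<j$. The transport of $\pa\alpha\beta\gamma$ from $w_j$ to $w_{j-1}$ keeps $\alpha$ and $\gamma$, and produces the following middle part and final carry:
\begin{gather*}
\varnothing\mapsto(\varnothing;0),\qquad 1\mapsto(\varnothing;1),\qquad 11\mapsto(11;0),\\
(010,\ 111)\xrightarrow{\ \Phi_j\ }\big((1;0),\ (11;1)\big),\\
(0101,\ 1010,\ 1111)\xrightarrow{\ Q_j^{-1}\ }\big((0101;0),\ (1010;0),\ (1111;0)\big).
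\end{gather*}
In these cases the lower path does not use the bottom $r_j$-critical edge.

Moreover $o^u\mapsto(0^m;u)$, and here the lower path does not use the top $r_j$-critical edge.
\end{lemma}

\begin{proof}
Put $r=r_j$. While $\alpha0^d$ is read, the lower path runs on the arc opposite to the $r$-arc, and arrives at $\Delta r$ without using a critical edge. So these bits are copied, and the next step is critical.

Now read $\beta$, together with the following $0$ if $\beta$ has even length. Rules (a) and (b) give
\begin{gather*}
0\mapsto(0;0),\qquad 1\mapsto(0;1),\qquad 110\mapsto(011;0),\qquad 10100\mapsto(00101;0),\\
(010,\ 111)\xrightarrow{\ \Phi_j\ }\big((010;0),\ (011;1)\big),\\
(01010,\ 11110)\xrightarrow{\ \Phi_j\ }\big((01010;0),\ (01111;0)\big).
\end{gather*}
In every case, the first output bit completes the climb of the lower path to $\Delta$. In the output $(010;0)$ the last bit starts the descent. In all other outputs the lower path is at $\Delta$, and its next step is on the $r$-arc.

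The remaining steps do not return to the top edge. They do not use an edge at $e$ either, since the lower path ends at an element of length at least $d+1+|\gamma|$. So the remaining bits are copied. As $Q_j^{-1}=\pi\Phi_j^{13}$, this is the first statement.

For $o^u$, the lower path descends from $w_{j-1}$ to $e$ in $j-1$ steps. The $j$th step has colour $r$, so it writes $0$ and makes $u$ the carry. The lower path then climbs the $r$-arc, where it meets no further critical edge.
\end{proof}

\subsection{Solutions}

\begin{lemma}\label{coefficients}
The map $U_j$ acts as follows.

(1) For $j\geq1$: $\quad o^0\mapsto\pa{}{}{},\quad o^1\mapsto\pa{}1{},\quad \pa1{}{}\mapsto\pa{}{}1$.

(2) For $j\geq2$: $\quad\pa11{}\mapsto\pa{}11,\quad\pa1{}1\mapsto\pa{}{11}{}$.

(3) For $j\geq3$:
$$\big(\pa{010}{}{},\ \pa1{11}{}\big)\xrightarrow{\ \Phi_3\ }\big(\pa{}{}{010},\ \pa{}{11}1\big).$$

(4) For $j\geq4$:
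$$\big(\pa{010}1{},\ \pa1{010}{},\ \pa1{111}{}\big)\xrightarrow{\ Q_jQ_3Q_j\ }\big(\pa{}{010}1,\ \pa{}1{010},\ \pa{}{111}1\big).$$

(5) For $j\geq4$:
$$\big(\pa{010}{}1,\ \pa1{}{010},\ \pa1{11}1\big)\xrightarrow{\ Q_jQ_{j-1}\cdots Q_2\ }\big(\pa{}{0101}{},\ \pa{}{1010}{},\ \pa{}{1111}{}\big).$$
\end{lemma}

\begin{proof}
We use (\ref{recursion}), Lemma \ref{transport} and induction on $j$.

(1) The paths $o^0$ and $\pa{}{}{}$ are both transported to $(0^m;0)$. The paths $o^1$ and $\pa{}1{}$ are both transported to $(0^m;1)$. This proves the first two formulas. For $j=1$ the third formula is the same as the second. For $j>1$ the transport keeps both of its sides, with carry $0$.

(2) The first formula is transported to the third formula of (1), with carry $1$. For $j=2$ the second formula is the same as the first. For $j>2$ the transport keeps both of its sides.

(3) Let $j=3$. The transport of $\pa{010}{}{}=010^{m-2}$ meets no critical edge, and gives $(o^1;0)$. The path $\pa1{11}{}=\pa111$ is transported to $(\pa1{}1;1)$. By (1) and (2), $U_2$ takes these to $(\pa{}1{};0)$ and $(\pa{}{11}{};1)$.

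The target pair equals $(\pa{}{010}{},\pa{}{111}{})$, and it is transported to the same two vectors by $\Phi_3$. So the matrix of $U_3$ is $\Phi_3^{-1}=\Phi_3$. For $j>3$ the transport keeps all four paths.

(4) The source triple is transported by $\Phi_j^{23}$ to
$$(\pa{010}{}{};1),\quad(\pa11{};0),\quad(\pa1{11}{};1).$$
By (2) and (3), $U_{j-1}$ takes this triple by $\Phi_3^{13}$ to
$$(\pa{}{}{010};1),\quad(\pa{}11;0),\quad(\pa{}{11}1;1).$$
The target triple is transported to the latter by $\Phi_j^{23}\pi$. So the matrix of $U_j$ is
$$\pi\Phi_j^{23}\,\Phi_3^{13}\,\Phi_j^{23}=Q_jQ_3Q_j.$$

(5) For $j=4$ the two triples are those of (4), and $Q_4=Q_2$. For $j>4$ the transport is the identity on the source triple and $Q_j^{-1}$ on the target triple. So each step multiplies the matrix by $Q_j$ on the left.
\end{proof}

\begin{proposition}\label{braid}
If $m=3$, then $L_sL_tL_s\cong L_tL_sL_t$ in $\mathcal E$.
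\end{proposition}

\begin{proof}
There are seven paths of each kind from $\Delta$, namely all strings of three bits except $011$. By Lemma \ref{coefficients} with $j=m=3$, the map $U_3$ is
$$000\mapsto000,\qquad001\leftrightarrow100,\qquad101\leftrightarrow110,\qquad(010,111)\xrightarrow{\ \Phi(a_s)\ }(010,111).$$
Since $a_s=a_t$, the same formulas give $\widetilde U_3$. Now (\ref{flat}) follows from $\Phi(a_s)^2=1$, and Lemma \ref{initial} applies.
\end{proof}

\subsection{The obstruction}

\begin{proposition}\label{product}
If $m\geq4$ and $H(I_2(m))$ has a categorification over $\Lambda$, then the roots $a_s,a_t$ of Proposition \ref{embedding} satisfy
$$Q_{m+3}Q_{m+2}\cdots Q_2=1.$$
\end{proposition}

\begin{proof}
The two alternating products of $m$ objects $X_s,X_t$ are isomorphic. Tensoring with an isomorphism between them gives a natural isomorphism $G\to G'$, which commutes with the associator. By Proposition \ref{embedding} it satisfies (\ref{recursion}) for a twisted connection. After normalizing its value at $e$, we conclude that (\ref{flat}) holds for this twisted connection.

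We show that the twist cancels. Suppose a lower path avoids the bottom critical edge. Then the change of length along the carry, which starts at $1$, is altered only at the top edge. So the twist contributes the total factor $\mu_r^{1-h}$, where $h$ belongs to the final carry. Multiplication by this factor commutes with $R_r(U_{j-1})$, so it drops out of (\ref{recursion}).

In the proof of Lemma \ref{coefficients}, the only transport which uses the bottom edge is that of $o^u$. It acquires no factor, whereas the transports of $\pa{}{}{}$ and $\pa{}1{}$ acquire $\mu_r^2$ and $\mu_r$. Hence
$$U_1o^0=\mu_s^{-2}\pa{}{}{},\qquad U_1o^1=\mu_s^{-1}\pa{}1{},\qquad U_2o^1=\mu_s^{-2}\mu_t^{-1}\pa{}1{}.$$

Both formulas of Lemma \ref{coefficients}(2) were derived from $U_1o^1$ alone, so they are multiplied by $\mu_s^{-1}$. Therefore
$$\widetilde U_mU_m(10^{m-2}1)=\mu_s^{-1}\widetilde U_m(110^{m-2})=\mu_s^{-1}\mu_t^{-1}\,10^{m-2}1,$$
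and (\ref{flat}) forces $\mu_s\mu_t=1$. Thus $U_2o^1$ also has the factor $\mu_s^{-1}$. It follows that the matrices in (3), (4) and (5) are multiplied by $\mu_s^{-1}$ for $U_j$, and by $\mu_t^{-1}$ for $\widetilde U_j$. These factors cancel in $\widetilde U_mU_m$.

Finally take $j=m$, so that $d=0$. As bit strings, the target triple of (5) is the source triple of (4), and the source triple of (5) is the target triple of (4). Apply (5) to $U_m$ and (4) to $\widetilde U_m$. Exchanging $s$ and $t$ shifts the indices of the $Q_i$ by one, so (\ref{flat}) gives
$$Q_{m+1}Q_4Q_{m+1}\cdot Q_m\cdots Q_2=1.$$
We have $Q_{m+1}=Q_{m+3}$. Also $Q_4=Q_{m+2}$, because either $m$ is even or $a_s=a_t$.
\end{proof}

\begin{theorem}\label{obstruction}
Suppose $m\geq4$ and $H(I_2(m))$ has a categorification over $\Lambda$. Then either $5$ divides $m+2$, or $m$ is even and $x^2+3x+1$ divides $1+x+\cdots+x^{m/2}$ in $\Lambda[x]$.

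In particular $m\neq5$. If $m=4$, then $2=0$ in $\Lambda$. If $m=6$, then $3=0$ in $\Lambda$.
\end{theorem}

\begin{proof}
Write $a=a_s$ and $b=a_t$. The matrix
$$Q_3=\begin{bmatrix}0&a&a\\1&0&0\\0&1&-a\end{bmatrix}$$
has characteristic polynomial $x^3+ax^2-ax-1$, and
$$(x^3+ax^2-ax-1)(x^2-ax+1)=x^5-1.$$
So $Q_3$ has order exactly $5$ over the residue field. If $a=b$ in the residue field, then Proposition \ref{product} gives $5\mid m+2$.

Otherwise $m$ is even and $a-b$ is a unit. From $(a-b)(a+b+1)=0$ we get $a+b=ab=-1$. Then
$$Y=Q_3Q_2=\begin{bmatrix}a&a&1\\0&b&b\\1&-a&-1\end{bmatrix}$$
has characteristic polynomial $(x-1)(x^2+3x+1)$.

The first basis vector is cyclic for $Y$, because $b$ is a unit. Hence a polynomial annihilates $Y$ only if it is divisible by the characteristic polynomial. By Proposition \ref{product}, $Y^{m/2+1}=1$. Cancelling the monic factor $x-1$ gives the stated divisibility.

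Modulo $x^2+3x+1$ we have
$$1+x+x^2\equiv-2x,\qquad1+x+x^2+x^3\equiv6x+3.$$
Since $5$ divides none of $6,7,8$, the last three assertions follow.
\end{proof}

\begin{remark}
The cubic $x^3+ax^2-ax-1$ is the one responsible for the period $5$ in \cite{Liu}. The case $a\neq b$ cannot occur for subfactors, since only one of the two roots is unitary.
\end{remark}

\section{Weyl groups}

\subsection{Simply laced types}

Let $W$ be of type $ADE$, and take all $a_s$ equal to one root $a\in\Lambda$.

\begin{lemma}\label{all braids}
The objects $L_s$ of $\mathcal E$ satisfy the braid relations of $W$ up to isomorphism.
\end{lemma}

\begin{proof}
Let $J=\{s,t\}$, and let $\mathcal M_J$, $\mathcal E_J$ be the categories attached to $W_J$. There is a braid isomorphism $U$ in $\mathcal E_J$. If $st$ has order $3$, this is Proposition \ref{braid}. If $st=ts$, it holds because $\mathcal M_J=\Fib(a)\boxtimes\Fib(a)$, with $s$ and $t$ acting on different factors.

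Let $D$ be the set of shortest representatives of the cosets $W_Jx$. For $v\in W_J$ and $x\in D$ we have $\ell(vx)=\ell(v)+\ell(x)$. So, for the left actions of $s$ and $t$, the category $\mathcal M$ is a sum of copies of $\mathcal M_J$ indexed by $D$. Let $U$ act on every copy.

It remains to check compatibility with the right action of each $r\in S$. By Deodhar's lemma \cite[Lemma 2.1.2]{GP}, for $x\in D$ either $xr=qx$ with $q\in J$, or $xr\in D$.

In the first case, the copy indexed by $x$ is stable under $R_r$. On it, the action of $r$ and its bimodule structures are those of $q$ on $\mathcal M_J$. They are compatible with $U$, since $U$ is a morphism of $\mathcal E_J$.

In the second case, the copies indexed by $x$ and $xr$ together form $\mathcal M_J\boxtimes\Fib(a)$. Here $U$ acts on the first factor and $r$ on the second, so they are compatible again.
\end{proof}

\begin{theorem}\label{ADE}
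If $W$ is of type $ADE$ and $\Lambda$ contains a root of $a^2+a=1$, then $H(W)$ has a categorification $\mathcal C_W$ over $\Lambda$. The group of diagram automorphisms acts on $\mathcal C_W$ by linear monoidal autoequivalences, with $\sigma(X_w)\cong X_{\sigma(w)}$.
\end{theorem}

\begin{proof}
Let $X_w\in\mathcal E$ be the product of the $L_s$ along a reduced word of $w$. Any two reduced words are related by braid moves. So by Lemma \ref{all braids}, $X_w$ is well defined up to isomorphism.

We have $X_w[e]=[w]$. By Lemma \ref{initial}, $\Hom(X_v,X_w)$ embeds in $\Hom([v],[w])$. It is therefore $0$ for $v\neq w$, and $\Lambda$ for $v=w$.

If $sw>w$, then $L_sX_w\cong X_{sw}$. If $sw<w$, then
$$L_sX_w\cong L_sL_sX_{sw}\cong X_{sw}\oplus X_w.$$
Let $\mathcal C_W$ be the full subcategory of objects isomorphic to direct sums of the $X_w$. It is closed under the tensor product and has the fusion rules of $H(W)$. It is rigid because each $L_s$ is self-dual.

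A diagram automorphism acts on $\mathcal M$ by relabelling the grading, and permutes all the module and bimodule structures. Conjugation by it gives the required action on $\mathcal E$, and this action preserves $\mathcal C_W$.
\end{proof}

\subsection{Folding in characteristic $p$}

Let $\sigma$ be a diagram automorphism of prime order $p$ from the following table.
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
$W$&$A_{2n-1}$, $n\geq2$&$E_6$&$D_4$\\
\hline
$p$&$2$&$2$&$3$\\
\hline
$W^\sigma$&$B_n$&$F_4$&$G_2$\\
\hline
\end{tabular}
\end{center}
Each orbit $I\subset S$ consists of commuting generators. For $J\subset I$, put $s_J=\prod_{s\in J}s$. The fixed subgroup $W^\sigma$ is a Coxeter group of the indicated type, with generators $s_I$. A word in the $s_I$ is reduced in $W^\sigma$ if and only if its expansion is reduced in $W$; see \cite{Ste} and \cite[Appendix]{Lus}.

Let $k$ be a perfect field of characteristic $p$ containing a root of $a^2+a=1$, for instance $\mathbb F_{p^2}$. Consider $\mathcal C_W$ over $k$. Its equivariant objects for $\langle\sigma\rangle\cong\mathbb Z/p$ form a rigid monoidal category. For two equivariant objects, $\sigma$ acts on the space of morphisms between the underlying objects, and the equivariant morphisms are the invariants. Among them are the \emph{norms}
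$$N(f)=f+\sigma(f)+\cdots+\sigma^{p-1}(f).$$

If $g$ is equivariant, then $g\circ N(f)=N(g\circ f)$ and $g\otimes N(f)=N(g\otimes f)$, and likewise on the other side. So the norms form a two-sided tensor ideal.

\begin{definition}
Let $\mathcal T$ be the quotient of the category of equivariant objects by the ideal of norms. It is an additive, $k$-linear, rigid monoidal category.
\end{definition}

\begin{lemma}\label{tate}
\mbox{}

(1) For $w\in W^\sigma$, the object $X_w$ has a unique equivariant structure. The resulting objects $Y_w$ satisfy $\Hom_{\mathcal T}(Y_v,Y_w)=\delta_{vw}k$.

(2) Suppose an equivariant object $Z$ has underlying object $\bigoplus_{w\in\Omega}X_w$, for a subset $\Omega\subset W$. Then $Z\cong\bigoplus_{w\in\Omega\cap W^\sigma}Y_w$ in $\mathcal T$.
\end{lemma}

\begin{proof}
(1) An isomorphism $\sigma(X_w)\to X_w$ is an equivariant structure when its $p$-fold iterate, which is a nonzero scalar, equals $1$. Rescaling the isomorphism by $\lambda$ multiplies this scalar by $\lambda^p$. Since $\lambda\mapsto\lambda^p$ is a bijection of $k^\times$, exactly one choice works.

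The group acts trivially on $\Hom(X_w,X_w)=k\cdot\mathrm{id}$. So the norm on this space is multiplication by $p$, which is zero.

(2) The endomorphism algebra of the underlying object is $k^\Omega$, and $\sigma$ permutes its primitive idempotents as it permutes $\Omega$. The idempotent of a fixed element $w$ is equivariant, and by (1) it cuts out a copy of $Y_w$. The other idempotents form free orbits. Their sum is a norm, so the corresponding summand is zero in $\mathcal T$.
\end{proof}

\begin{theorem}\label{folding}
The direct sums of the objects $Y_w$, $w\in W^\sigma$, form a categorification of $H(W^\sigma)$ over $k$.
\end{theorem}

\begin{proof}
Let $I$ be an orbit and $w\in W^\sigma$. If $s_Iw>w$ in $W^\sigma$, then the lengths add in $W$. So the underlying object of $Y_{s_I}\otimes Y_w$ is $X_{s_Iw}$, and $Y_{s_I}\otimes Y_w\cong Y_{s_Iw}$.

Otherwise $w=s_Iv$ with $\ell(w)=|I|+\ell(v)$. In $H(W)$ we have
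$$h_{s_I}h_w=\prod_{s\in I}(1+h_s)\,h_v=\sum_{J\subset I}h_{s_Jv}.$$
The elements $s_Jv$ are distinct. Since $I$ is a single orbit and $v$ is fixed, $s_Jv$ is fixed by $\sigma$ only for $J=\varnothing$ and $J=I$. By Lemma \ref{tate}(2),
$$Y_{s_I}\otimes Y_w\cong Y_v\oplus Y_w\quad\text{in }\mathcal T.$$

These are the fusion rules of $H(W^\sigma)$. Each $Y_w$ is a product of objects $Y_{s_I}$, so the direct sums of the $Y_w$ are closed under the tensor product. Their morphism spaces are given by Lemma \ref{tate}(1). The left and right duals of $Y_w$ have underlying object $X_{w^{-1}}$, so both are $Y_{w^{-1}}$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{main1}]
Apply Theorem \ref{folding} over $\overline{\mathbb F}_p$, to $A_3$ for $p=2$ and to $D_4$ for $p=3$. We obtain fusion categories with Grothendieck rings $H(I_2(4))$ and $H(I_2(6))$, of ranks $8$ and $12$. By Theorem \ref{obstruction}, $p=0$ in any local ring over which the corresponding fusion ring has a categorification.
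\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Existence follows from Theorems \ref{ADE} and \ref{folding}. Conversely, suppose $W$ is not of type $ADE$. Then it has a standard parabolic subgroup $I_2(m)$, with $m=4$ for $B_n$ and $F_4$, with $m=6$ for $G_2$, and with $m=5$ for $I_2(5)$, $H_3$ and $H_4$. By Theorem \ref{obstruction}, the first case forces $p=2$, the second forces $p=3$, and the third is impossible.
\end{proof}

\begin{remark}
That the folded categories do not lift to characteristic zero can also be deduced from \cite{HL1,HL2}, where braid relations of length at least $4$ are excluded over $\mathbb C$ by means of formal codegrees. This gives a second proof of that part, independent of Theorem \ref{obstruction}.
\end{remark}

\appendix
\section{The Fibonacci associator over a local ring}

We prove Lemma \ref{fib}. Choose a skeleton in which the associators involving the unit are trivial, and label $\one,\tau$ by $0,1$. The remaining data are a unit $z=F^{111}_0$ and a matrix $(A_{ij})=F^{111}_1$. The pentagon equation for four copies of $\tau$, with total channel $n$, reads
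$$F^{f11}_{n;gl}\,F^{11l}_{n;fk}=\sum_hF^{111}_{g;fh}\,F^{1h1}_{n;gk}\,F^{111}_{k;hl}.$$
We need four of its instances.
\begin{center}
\begin{tabular}{|c|c|}
\hline
$(n,f,g,l,k)$&equation\\
\hline
$(0,0,1,0,1)$&$1=A_{00}^2+zA_{01}A_{10}$\\
$(1,0,1,1,0)$&$A_{00}=zA_{01}A_{10}$\\
$(1,0,1,0,1)$&$0=A_{00}^2+A_{01}A_{11}A_{10}$\\
$(1,1,0,1,1)$&$A_{01}A_{11}=zA_{01}A_{11}$\\
\hline
\end{tabular}
\end{center}
By the first two equations, $a=A_{00}$ satisfies $a^2+a=1$, so it is a unit. By the third, $A_{01}$, $A_{10}$ and $A_{11}$ are units. The fourth then gives $z=1$. Hence $A_{01}A_{10}=a$ and $A_{11}=-a$.

Rescale the bases of $\Hom(\one,\tau\otimes\tau)$ and $\Hom(\tau,\tau\otimes\tau)$ by units $u_0$ and $u_1$. This fixes the diagonal entries of $A$ and multiplies the other two by $(u_0u_1^{-2})^{\pm1}$. So the associator can be brought to the form $\Phi(a)$.

A monoidal functor $\Fib(a)\to\Fib(b)$ with $\tau\mapsto\tau$ is given by such a pair $(u_0,u_1)$. Comparing associators gives $a=b$ and $u_0=u_1^2$. Rescaling $\tau$ by $u_1$ is then a monoidal isomorphism between this functor and the identity. \qed

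\end{document}
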